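\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{Question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Special Lagrangians in collapsing Calabi--Yau manifolds,
finite webs, and tropical cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact Calabi--Yau threefold with a Lefschetz K3 fibration, special
Lagrangian cycles of bounded period subconverge, as the Ricci-flat metric
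collapses, to a finite web which may end on the nodal fibres. No mass or
homology is lost. We also obtain calibrated limits for holomorphic fibrations
over bases of any dimension, and tropical limits of every dimension for compact
semiflat SYZ fibrations.
\end{abstract}

\section{Introduction and background}

When a Calabi--Yau manifold collapses along a fibration, its special
Lagrangians are expected to leave a combinatorial trace on the base. For K3
fibred threefolds the expected trace is a web ending on the singular fibres
\cite{KLMVW,GMN}; this is the Calabi--Yau case of the Donaldson--Scaduto
proposal \cite{DS}. For SYZ fibrations it is a tropical variety. Some of these
objects have been lifted to special Lagrangians \cite{CL,CLL,Pants}.

In the converse direction, Y. Li \cite{Li} recently proved that special
Lagrangians and associatives of linear volume growth subconverge to gradient
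cycles. That theorem concerns local model metrics, without singular fibres, and
limits of dimension one. We remove these restrictions for special Lagrangians,
and answer the following question in the settings described below.

\begin{Question}
On a compact collapsing Calabi--Yau manifold, what is the limit of an arbitrary
sequence of special Lagrangian cycles in a fixed homology class?
\end{Question}

\subsection{Adiabatic convergence}

Let $\pi:X\to B$ be a smooth fibre bundle with closed fibre $F$. Fix a metric
$g_B$ on the base and a smooth family of metrics $g_x$ on the fibres. A sequence
of metrics $g_i$ on $X$ is \emph{adiabatic}, with parameter
$\epsilon=\epsilon_i\to0$, if in local trivialisations
\[
g_i=(1+o(1))(g_B+\epsilon^2g_x)
\]
as quadratic forms, locally uniformly. A \emph{cycle} is a locally integral
current without boundary.

Fix $c\ge1$, and let $\Lambda$ be the local system
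$H_c(F,\Z)/\mathrm{torsion}$. For $\delta\in\Lambda$, let $|\delta|_x$ be the
least $g_x$-mass of a cycle in the class $\delta$. It is continuous in $x$, and
locally $\norm{\delta}\le C|\delta|_x$ for any fixed norm on $\Lambda\otimes\R$.
Following \cite{Li}, we consider $\Lambda$-valued rectifiable $k$-currents on
$B$ and their density measures,
\[
T=\delta\otimes\tau\,\HH^k|_\Gamma,\qquad \mu_T=|\delta|_x\,\HH^k|_\Gamma .
\]
Here $\tau$ is a unit tangent $k$-vector of the rectifiable set $\Gamma$, and
$\delta\ne0$ on $\Gamma$.

A compactly supported smooth $(k+c)$-form is \emph{adapted} if locally
$\alpha=\sum_{|J|=k}dx_J\wedge\alpha_J$, with each $\alpha_J$ closed on the
fibres. It defines an $H^c(F,\R)$-valued $k$-form $[\alpha]$ on $B$.

\begin{Def}
Cycles $L_i$ of dimension $k+c$ \emph{converge adiabatically} to $T$ if
$\int_{L_i}\alpha\to\langle T,[\alpha]\rangle$ for all adapted forms $\alpha$.
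\end{Def}

\subsection{Holomorphic fibrations and webs}\label{sect:hol}

Let $X$ be a compact K\"ahler $n$-fold with a nowhere vanishing holomorphic
volume form $\Omega$. Let $f:X\to Y$ be a holomorphic surjection with connected
fibres onto a compact K\"ahler manifold of dimension $0<k<n$, and put $c=n-k$.
Let $B\subset Y$ be the set of regular values, and let $\omega_\epsilon$ be the
Ricci-flat metric in the class $f^*[\omega_Y]+\epsilon^2[\omega_X]$.

We use one theorem about these metrics, due to Tosatti--Weinkove--Yang
\cite{TWY} (see also \cite{HT}): \emph{over $B$ they are adiabatic, for a
K\"ahler metric $g_B$ and the Ricci-flat fibre metrics in the class
$[\omega_X]$.}

A cycle $L$ is \emph{special Lagrangian of phase $\theta$} if
$\omega_\epsilon=0$ and $e^{-\ii\theta}\Omega>0$ on almost all of its oriented
tangent planes. Its \emph{period} is the homological invariant
$|\int_L\Omega|$. We scale $\Omega$ once, so that the mass of $L$ is
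$(1+o(1))\epsilon^c$ times its period. Each local section $\delta$ of $\Lambda$
gives a holomorphic $k$-form $\Omega_\delta=\int_\delta\Omega$ on $B$.

We call $f$ a \emph{Lefschetz K3 fibration} if $n=3$, $k=1$, the smooth fibres
are K3 surfaces, and each singular fibre has one singular point, at which
$f=z_1^2+z_2^2+z_3^2$.

\begin{Def}
A \emph{finite web of phase $\theta$} is a finite embedded graph
$\Gamma\subset Y$ whose open edges lie in $B$. Each edge is oriented and is
labelled by a nonzero flat section $\delta$ of $\Lambda$. We require:
\begin{enumerate}
\item Along each edge $e^{-\ii\theta}\Omega_\delta>0$, and $\delta$ is
represented by a special Lagrangian cycle in the fibre.
\item At a vertex in $B$, the outgoing labels sum to zero.
\item At a vertex which is a critical value, they sum to a multiple of the
vanishing cycle.
\end{enumerate}
\end{Def}

A finite web defines a $\Lambda$-valued current $T$, with
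$\mu_T=|\Omega_\delta|$ on the edges.

\subsection{Semiflat SYZ fibrations and tropical cycles}

Let $g=\sum g_{jl}\,dx_jdx_l$ be a Hessian metric on $B$, so that
$d\xi_j=\sum g_{jl}\,dx_l$ defines a second system of affine coordinates. On
$X=T^n\times B$, with $y\in\R^n/\Z^n$, we take
\[
\omega_\epsilon=\epsilon\sum d\xi_j\wedge dy_j,\qquad
\Omega_\epsilon=\bigwedge_1^n(\epsilon\,dy_j-\ii\,dx_j),\qquad
g_\epsilon=\sum g_{jl}(dx_jdx_l+\epsilon^2dy_jdy_l).
\]
The form $\Omega_\epsilon$ has modulus $(\det g)^{-1/2}$ on unit Lagrangian
planes. Fix $1\le k\le n-1$ and $c=n-k$. Let $\hat\Omega$ be the coefficient of
$\epsilon^c$ in $\re(\ii^{\,k}\Omega_\epsilon)$. It involves exactly $k$ base
differentials.

A $k$-plane $\tau$ which is rational in the coordinates $\xi$ has a
\emph{conormal torus} $T_\tau\subset T^n$, with Lie algebra
$\{y:\sum y_jd\xi_j|_\tau=0\}$. We orient it so that $\hat\Omega>0$ on
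$\tau\times T_\tau$.

\begin{Def}
A \emph{tropical $k$-cycle} is a closed $\Lambda$-valued current
$\sum m_\sigma[T_\sigma]\otimes\sigma$. Here $\sigma$ runs over the $k$-cells of
a locally finite polyhedral complex with rational slopes in the coordinates
$\xi$, and the $m_\sigma$ are positive integers.
\end{Def}

Closedness is the usual balancing condition of tropical geometry.

\subsection{Main results}

Our main theorem makes no assumption on the topology or the singularities of
the cycles.

\begin{thm}\label{thm:web}
Let $f:X\to Y$ be a Lefschetz K3 fibration. Let $L_i$ be special Lagrangian
cycles for the Ricci-flat metrics $\omega_{\epsilon_i}$, with $\epsilon_i\to0$,
phases $\theta_i$ and bounded periods. Along a subsequence
$\theta_i\to\theta$, and the $L_i$ converge adiabatically to a finite web $T$ of
phase $\theta$. Moreover:
\begin{enumerate}
\item The measures $f_*(e^{-\ii\theta_i}\Omega|_{L_i})$ converge to $\mu_T$ on
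all of $Y$.
\item The sets $f(\spt L_i)$ converge in Hausdorff distance to the graph of
$T$.
\item For large $i$, the class $[L_i]\in H_3(X,\R)$ is constant and is
determined by $T$.
\end{enumerate}
\end{thm}

Thus a class which carries no web contains no special Lagrangian cycle for
small $\epsilon$. Here is an example, on the side of a wall where Joyce's
picture \cite{Joyce} predicts that a special Lagrangian connected sum has
disappeared.

\begin{cor}\label{cor:wall}
There is a smooth hypersurface $X\subset\PP^1\times\PP^3$ of bidegree $(2,4)$,
close to one with an $A_2$ singularity, with the following property. For a pair
of vanishing cycles $\gamma_1,\gamma_2$ of the singularity, with
$\gamma_1\cdot\gamma_2=\pm1$, and for all small $\epsilon$, the class
$\gamma_1+\gamma_2$ contains no special Lagrangian cycle.
\end{cor}

Away from the singular fibres we can treat every holomorphic fibration.

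\begin{thm}\label{thm:hol}
In the setting of Section \ref{sect:hol}, let $L_i$ be special Lagrangian cycles
of bounded period, with phases $\theta_i\to\theta$. A subsequence converges
adiabatically over $B$ to a closed $\Lambda$-valued rectifiable $k$-current $T$,
and $f_*(e^{-\ii\theta_i}\Omega|_{L_i})\to\mu_T$ on $B$. At almost every point
of $\Gamma$, the plane $\tau$ is Lagrangian, the class $\delta$ is represented
by a special Lagrangian cycle in the fibre, and
$e^{-\ii\theta}\Omega_\delta(\tau)=|\delta|_x$. If $k=1$, then $T$ is carried by
a locally finite graph in $B$.
\end{thm}

For compact semiflat fibrations we obtain an exact criterion. Let $B$ be a
torus, the quotient of $\R^n_x$ by a lattice. Let $\mathbf M_\epsilon$ denote
mass for the metric $(\det g)^{-1/n}g_\epsilon$, so that
$\mathbf M_\epsilon(L)\ge|\int_L\Omega_\epsilon|$, with equality for special
Lagrangians. Write $\gamma\in H_n(X,\Z)$ as $\sum\gamma_j$, with
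$\gamma_j\in H_j(B)\otimes H_{n-j}(T^n)$.

\begin{thm}\label{thm:trop}
Suppose $\gamma_k\ne0$, and $\gamma_j=0$ for $j>k$. Let $L_i$ be cycles in the
class $\gamma$, such that
\begin{equation}\label{eqn:ratio}
\mathbf M_{\epsilon_i}(L_i)\Big/\Big|\int_\gamma\Omega_{\epsilon_i}\Big|\to1 ;
\end{equation}
for instance, special Lagrangian cycles. Up to reversing orientation, a
subsequence converges adiabatically to a tropical $k$-cycle $T$ of class
$\gamma_k$, and $\epsilon^{-c}\pi_*\norm{L_i}\to\mu_T$. Conversely, every
tropical $k$-cycle of class $\gamma_k$ is the limit of cycles in the class
$\gamma$ satisfying \eqref{eqn:ratio}.
\end{thm}

For $k\le2$ there is a local version, which tolerates perturbations. It covers
both intermediate dimensions for threefolds, on any region where the metric is
asymptotically semiflat. The case $k=1$ is essentially due to Li \cite{Li}.

\begin{thm}\label{thm:local}
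Let $B$ be a domain and $k\le2$. Let $(\omega_i,\Omega_i)$ be almost
Calabi--Yau structures whose difference from
$(\omega_{\epsilon_i},\Omega_{\epsilon_i})$ tends to zero locally uniformly in
the $g_{\epsilon_i}$-norm. Let $L_i$ be special Lagrangian cycles with phases
tending to $-k\pi/2$, and with mass $O(\epsilon^{c})$ over compact sets. Then a
subsequence converges adiabatically to a tropical $k$-cycle, possibly zero.
\end{thm}

This local statement fails for $k=3$ (Example \ref{eg:sharp}). All of these are
compactness results. We do not construct special Lagrangians from webs or
tropical cycles, and the existence conjecture of \cite{DS} is not settled here.

\textbf{Organization}. Section \ref{sect:lsc} proves a lower bound for the mass
of collapsing cycles, which replaces the monotonicity formula for $L_i$ used in
\cite{Li}. Section \ref{sect:limit} shows that the limits are calibrated.
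Section \ref{sect:reg} proves that they are polyhedral, or finite webs; the main
difficulty is at the nodal fibres.

\section{Lower semicontinuity of mass}\label{sect:lsc}

The cycles in this section need not be calibrated. The slicing method is
modelled on the lower bounds for Ginzburg--Landau energies in \cite{JS,ABO}.

We work in a trivialisation over a ball $B\subset\R^d$. Choose closed $c$-forms
$\beta_b$ on $F$ whose classes are dual to a basis of $\Lambda$. To a
$(k+c)$-cycle $L$ we attach the $\Lambda\otimes\R$-valued $k$-current $T_L$ with
components $\alpha\mapsto L(\pi^*\alpha\wedge\beta_b)$. It is closed, and
\begin{equation}\label{eqn:comass}
\norm{T_L}\le C\epsilon^{-c}\pi_*\norm{L}.
\end{equation}
We begin with $k=0$, where $T_L$ is a vector-valued measure.

\begin{lem}\label{lem:atoms}
Let $S_i$ be $c$-cycles and $0<a_i\le1$. Suppose that
$a_i^{-1}\epsilon^{-c}\pi_*\norm{S_i}\to\lambda$ and
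$a_i^{-1}T_{S_i}\to\varsigma$ as Radon measures.
\begin{enumerate}
\item If $a_i\equiv1$, then $\varsigma$ is a locally finite sum
$\sum\delta_j[x_j]$, with $\delta_j\in\Lambda$ and
$|\delta_j|_{x_j}\le\lambda(\{x_j\})$.
\item If $a_i\to0$, then $\varsigma=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a small ball $B_r(x)$ with $\lambda(\partial B_r(x))=0$. By the slicing
inequality there are radii $r_i\in(r,r+\sqrt\epsilon)$ such that the restriction
$S_i'$ of $S_i$ to $\pi^{-1}B_{r_i}(x)$ has boundary of mass at most
$Ca_i\epsilon^{c-1/2}$.

The projection to $(F,g_x)$ has Lipschitz constant $(1+Cr+o(1))/\epsilon$ on
this set. The image of $\partial S_i'$ therefore has mass at most
$Ca_i\sqrt\epsilon$. If $c=1$ it vanishes, being an integral $0$-current. If
$c\ge2$, the isoperimetric inequality on $F$ fills it with mass $o(a_i)$. Adding
the filling to the image of $S_i'$ gives a cycle $S_i''$ in $F$ with
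\[
[S_i'']=a_i\big(\varsigma(B_r(x))+o(1)\big),\qquad
\mathbf M(S_i'')\le a_i\big((1+Cr)\lambda(B_r(x))+o(1)\big).
\]
If $a_i\to0$, then $[S_i'']=0$ for large $i$, so $\varsigma(B_r(x))=0$. If
$a_i\equiv1$, then
\[
\varsigma(B_r(x))\in\Lambda,\qquad
|\varsigma(B_r(x))|_x\le(1+Cr)\lambda(B_r(x)).
\]
As $\Lambda$ is discrete, $\varsigma(B_r(x))=\varsigma(\{x\})$ for all small
admissible $r$. This gives the bound on the atoms, and shows that they are
locally finite in number. In both cases the non-atomic part of $\varsigma$
vanishes on arbitrarily small balls about every point. It is zero by the
Besicovitch differentiation theorem.
\end{proof}

We use the rectifiable slices theorem \cite{White,AK}: a normal $k$-current is
integer rectifiable if almost all of its slices by every linear map to $\R^k$
are integer rectifiable $0$-currents.

\begin{prop}\label{prop:lsc}
Let $k\ge1$, and let $L_i$ be $(k+c)$-cycles for which
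$\mu_i=\epsilon^{-c}\pi_*\norm{L_i}$ is locally bounded. Along a subsequence
$\mu_i\to\mu$, and:
\begin{enumerate}
\item The $L_i$ converge adiabatically to a closed $\Lambda$-valued rectifiable
$k$-current $T$.
\item $\mu\ge\mu_T$.
\item Let $k<j<k+c$. Let $\alpha$ be a test $j$-form on $B$, and let $\beta$ be
one of the forms $\beta_b$ chosen in degree $k+c-j$. Then
$\epsilon^{k-j}L_i(\pi^*\alpha\wedge\beta)\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eqn:comass} and the compactness of normal currents, we may assume
that $T_{L_i}\to T$ in the local flat norm, with $T$ closed. Fix a linear
surjection $p:\R^d\to\R^k$, and write $dp=dp_1\wedge\dots\wedge dp_k$. For almost
every $z$, the slice $S_{i,z}=\langle L_i,p\circ\pi,z\rangle$ is a $c$-cycle,
and $T_{S_{i,z}}=\langle T_{L_i},p,z\rangle$. By flat convergence, along a
subsequence these tend to $\langle T,p,z\rangle$ for almost every $z$
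\cite[4.3.1]{Federer}.

For a test function $\chi\ge0$, the slicing inequality and Fatou's lemma give
\[
\int\liminf_i\epsilon^{-c}\norm{S_{i,z}}(\chi)\,dz\le\int\chi\,|dp|_{g_B}\,d\mu .
\]
For almost every $z$, we apply Lemma \ref{lem:atoms} on $\{\chi>0\}$, along a
subsequence realising the lower limit. It shows that $\langle T,p,z\rangle$ is a
locally finite sum $\sum\delta_j[x_j]$, and that $\sum\chi(x_j)|\delta_j|_{x_j}$
is at most the integrand on the left. Hence $T$ is a $\Lambda$-valued
rectifiable current. The area formula gives
\[
\int\chi\,|dp(\tau)|\,d\mu_T\le\int\chi\,|dp|_{g_B}\,d\mu .
\]
The supremum of $|dp(\tau)|/|dp|_{g_B}$ over a countable dense set of maps $p$
is one. This proves item 2.

Now let $\alpha=\sum dx_J\wedge\alpha_J$ be adapted. On the fibres, Hodge theory
gives $\alpha_J=\sum a_{Jb}(x)\beta_b+d_F\eta_J$, with smooth dependence on $x$.
Thus $\alpha$ differs from $\sum a_{Jb}\,dx_J\wedge\beta_b$ by an exact form and
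by terms with at least $k+1$ base differentials. The first has zero integral
over $L_i$. The others have comass $O(\epsilon^{1-c})$, so their integral is
$O(\epsilon)$. This proves item 1, as in \cite{Li}.

For item 3, repeat the slicing argument with $(j,k+c-j)$ in place of $(k,c)$,
and with $a_i=\epsilon^{j-k}$. The currents $a_i^{-1}T_{L_i}$ are closed and have
locally bounded mass. By Lemma \ref{lem:atoms}, almost every slice of any
subsequential limit vanishes, so the limit is zero.
\end{proof}

\section{Limiting calibrated currents}\label{sect:limit}

\subsection{Holomorphic fibrations}

\begin{proof}[Proof of Theorem \ref{thm:hol}, apart from its last sentence]
The measures $f_*(e^{-\ii\theta_i}\Omega|_{L_i})$ have bounded total mass, and
equal $(1+o(1))\epsilon^{-c}f_*\norm{L_i}$. Proposition \ref{prop:lsc} gives $T$
and $\mu$ on $B$. In base coordinates
$\Omega=dw_1\wedge\dots\wedge dw_k\wedge\Omega_w$, where $\Omega_w$ restricts to
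a holomorphic volume form on each fibre. So $\chi\Omega$ is adapted for every
test function $\chi$ on $B$, and
\[
\mu=e^{-\ii\theta}\Omega_\delta(\tau)\,\HH^k|_\Gamma .
\]
Choose the coordinates to be unitary at a given point $x$. By our
normalisation, $\Omega_w$ then has modulus one on unit Lagrangian planes of the
fibre. The Harvey--Lawson inequality \cite{HL}, on the base and on the fibre,
gives
\[
|\Omega_\delta(\tau)|=|dw_1\wedge\dots\wedge dw_k(\tau)|\,
\Big|\int_\delta\Omega_w\Big|\le|\delta|_x .
\]
Since $\mu\ge\mu_T$, equality holds almost everywhere. Thus $\mu=\mu_T$, the
plane $\tau$ is Lagrangian, and a mass minimiser in $\delta$ is special
Lagrangian.
\end{proof}

\subsection{Semiflat fibrations}

Call a $\Lambda$-valued rectifiable current \emph{positive conormal} if, almost
everywhere, $\tau$ is rational and $\delta$ is a positive multiple of
$[T_\tau]$. Proposition \ref{prop:poly} below shows that a closed positive
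conormal current is a tropical cycle.

\begin{proof}[Proof of Theorem \ref{thm:trop}]
Since $\Omega_\epsilon$ has constant coefficients,
$\epsilon^{-c}|\int_\gamma\Omega_\epsilon|\to|\hat\Omega(\gamma_k)|$. Reverse
orientation if necessary so that $\hat\Omega(\gamma_k)\ge0$. Proposition
\ref{prop:lsc} gives a limit $T$ of class $\gamma_k$.

View $\delta$ as a $c$-vector in $\R^n_y$, with Euclidean norm $\norm{\delta}_g$.
The pairing $\hat\Omega(\tau\otimes\delta)$ is the determinant of
$\tau\wedge\delta$. Hence
\begin{equation}\label{eqn:pointwise}
\sqrt{\det g}\;\hat\Omega(\tau\otimes\delta)\le\norm{\delta}_g\le|\delta|_x .
\end{equation}
Equality in the first inequality forces $\delta$ to be a positive multiple of
the oriented $g$-orthogonal complement of $\tau$. This complement is
$\{y:\sum y_jd\xi_j|_\tau=0\}$, and it is then rational because $\delta$ is
integral. By \eqref{eqn:ratio},
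\[
\int\frac{d\mu}{\sqrt{\det g}}=\hat\Omega(\gamma_k)=\langle T,\hat\Omega\rangle
\le\int\frac{d\mu_T}{\sqrt{\det g}}\le\int\frac{d\mu}{\sqrt{\det g}} .
\]
So $\mu=\mu_T$ and $T$ is positive conormal. By Proposition \ref{prop:poly} it
is tropical.

For the converse, let $T=\sum\delta_\sigma\otimes\sigma$, with
$\delta_\sigma=m_\sigma[T_\sigma]$. Choose cycles $S(\delta)$ in $T^n$
representing the classes $\delta$, additively in $\delta$. Then
$\sum\sigma\times S(\delta_\sigma)$ is a cycle of class $\gamma_k$. Write
$m_\sigma T_\sigma-S(\delta_\sigma)=\partial R_\sigma$. Adding the boundaries
$\pm\partial(\sigma\times R_\sigma)$ gives the homologous cycle
\[
\sum m_\sigma\,\sigma\times T_\sigma\pm\sum\partial\sigma\times R_\sigma .
\]
We add fixed product cycles representing $\gamma_j$ for $j<k$. The first sum has
mass $\epsilon^c\hat\Omega(\gamma_k)$, and all other terms have mass
$O(\epsilon^{c+1})$. This proves \eqref{eqn:ratio}, and the adiabatic limit is
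$T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $T$ be given by Proposition \ref{prop:lsc}. The tangent planes of $L_i$ are
$o(1)$-close to special Lagrangian planes of phase $-k\pi/2$ for the model
structure.

Take a test $(k-1)$-form $\alpha$ on $B$ and a constant $(c-1)$-form $\beta$ on
$T^n$. The form $\alpha\wedge\beta\wedge\sum d\xi_j\wedge dy_j$ is adapted. It
has size $o(\epsilon^{-c})$ on $L_i$, because $\omega_\epsilon|_{L_i}=o(1)$. In
the limit we find, almost everywhere,
\[
\sum_j(\alpha\wedge d\xi_j)(\tau)\,(\beta\wedge dy_j)(\delta)=0 .
\]
As $\alpha$ varies, the vector with components $v_j=(\alpha\wedge d\xi_j)(\tau)$
ranges over the plane $\tau$. So $\delta$ is annihilated by contraction with
$\sum v_jdy_j$ for all $v\in\tau$. It follows that $\tau$ is rational and that
$\delta$ is an integer multiple of $[T_\tau]$.

It remains to find the sign. Write the model calibration as
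\[
\varphi=\sqrt{\det g}\,\re(\ii^{\,k}\Omega_\epsilon)=\sum\varphi_j,
\]
where $\varphi_j$ has $j$ base differentials. Only $j\equiv k$ modulo $2$
occurs. On a calibrated plane, $v^\flat\wedge\iota_v\varphi$ evaluates to the
squared length of the tangential part of $v$. Summing over an orthonormal
horizontal frame gives $\sum j\varphi_j\ge0$ on that plane. Hence, for
$\chi\ge0$,
\[
\liminf\ \epsilon^{-c}\sum_j j\int_{L_i}\chi\varphi_j\ge0 .
\]
The terms with $k<j<n$ tend to zero by item 3 of Proposition \ref{prop:lsc}. The
term $j=n$ vanishes for large $i$, since $\pi_*L_i$ is an integer multiple of
$[B]$ whose mass tends to zero locally. As $k\le2$, the only term left is $j=k$.
Therefore $\langle T,\chi\sqrt{\det g}\,\hat\Omega\rangle\ge0$, so $T$ is
positive conormal, and Proposition \ref{prop:poly} applies.
\end{proof}

\begin{eg}\label{eg:sharp}
Take $g$ Euclidean. For $k=2$, a union of about $\epsilon^{-2}$ suitably
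oriented fibres satisfies the hypotheses of Theorem \ref{thm:local}. It has
$T=0$, while $\mu$ can be Lebesgue measure. So the equality $\mu=\mu_T$ can fail
locally.

For $n=4$ and $k=3$, let
$L=\{x_4=0,\ \epsilon y_j=\sqrt3\,x_j\text{ for }j\le3\}$. Then
$\ii^{\,3}\Omega_\epsilon=-8\epsilon\,\hat\Omega$ on $L$. With the calibrated
orientation, $L$ converges to a hyperplane of weight $-1$.
\end{eg}

\section{Regularity of the limits}\label{sect:reg}

\subsection{Polyhedral structure}

The next proof reduces to hypersurfaces by generic projections, an idea taken
from Bieri--Groves \cite{BG}. For hypersurfaces it uses a convex potential, as
in Lagerberg \cite{Lagerberg}.

\begin{prop}\label{prop:poly}
A closed positive conormal current $T$ of locally finite mass is a tropical
cycle.
\end{prop}

\begin{proof}
We work near a point $\xi=0$, using the Euclidean metric of the coordinates
$\xi$. Poincar\'e duality on $T^n$ identifies $[T_\tau]$ with the primitive
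integral $k$-vector along $\tau$. Thus
\[
T=\rho\,\tau\otimes\tau\,\HH^k|_\Gamma,\qquad
\rho\tau\in\textstyle\bigwedge^k\Z^n,\qquad\rho\ge1 .
\]
For a test vector field $V$, pair $\partial T=0$ with
$\sum_{|J|=k}d\xi_J\otimes\iota_Vd\xi_J$. This gives
$\int\rho\operatorname{div}_\tau V\,d\HH^k=0$, so $(\Gamma,\rho)$ is a stationary
varifold. By the monotonicity formula, $\rho$ is locally bounded. Hence only
finitely many tangent planes $\tau_1,\dots,\tau_N$ occur near $0$.

The monotonicity formula also gives
\[
\int\operatorname{dist}(\xi,\tau(\xi))^2\,|\xi|^{-k-2}\rho\,d\HH^k<\infty
\]
near $0$, and a lower mass bound in every ball centred on $\spt T$. Together
these show that, close enough to $0$, the support lies in any prescribed
conical neighbourhood of $\bigcup\tau_a$.

Let $p:\R^n\to\R^{k+1}$ be an integral linear surjection which is injective on
each $\tau_a$. Then $|p(\xi)|\ge C^{-1}|\xi|$ on $\spt T$ near $0$. We may
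therefore restrict $T$ to a small ball and push forward both of its tensor
factors by $p$, obtaining a current which is closed near $0$. Under
$\bigwedge^k\R^{k+1}\cong(\R^{k+1})^*$, it becomes a symmetric positive
semidefinite matrix of measures $A$, with
$\operatorname{tr}A=p_*(\rho|p\tau|^2\HH^k|_\Gamma)$.

Each row of $A$ comes from an integral cycle of codimension one, so it is the
gradient of an integer-valued $BV$ function. By symmetry and positivity,
$A=D^2h$ for a convex function $h$ with $\nabla h\in\Z^{k+1}$ almost everywhere.
A convex function is the supremum of its tangent planes over any set of full
measure. So $h$ is locally the maximum of finitely many affine functions. Near
$0$, the measure $A$ is then carried by finitely many hyperplanes through $0$.

Thus, for almost every $\xi\in\Gamma$ near $0$, the point $p(\xi)$ lies on one
such hyperplane $H$. At almost every point of $\Gamma\cap p^{-1}H$, the tangent
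plane lies in $p^{-1}H$, so $p(\tau(\xi))=H$. We conclude that
$\xi\in\tau(\xi)+\ker p$.

For $v\notin\tau_a$, a generic $p$ is injective on $\tau_a+\R v$. We can
therefore choose finitely many $p$ with $\bigcap_p(\tau_a+\ker p)=\tau_a$ for
every $a$. It follows that $\spt T\subset\bigcup\tau_a$ near $0$. By the
constancy theorem, the weight is constant on each component of
$\tau_a\setminus\bigcup_{b\ne a}\tau_b$. So $T$ is a weighted rational fan near
every point, which proves the proposition.
\end{proof}

\subsection{Webs near a smooth fibre}

We return to Theorem \ref{thm:hol}, with $k=1$. In a coordinate $w$ on $Y$,
write $e^{-\ii\theta}\Omega_\delta=Z_\delta\,dw$. From now on $\tau$ is a unit
complex number, and lengths are measured in the $w$-plane. Then
\[
Z_\delta\tau=|Z_\delta|,\qquad\mu=|Z_\delta|\,\HH^1|_\Gamma .
\]
Given a centre $w_0$, let $M(r)$ be the $\mu$-measure of the disc $D_r(w_0)$.
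Let $\phi$ be the angle between $\tau$ and $w-w_0$, and let
$G_\delta=\int_{w_0}^wZ_\delta\,dw$.

\begin{lem}[Monotonicity formula]\label{lem:mono}
Let $0<a\le1$. Suppose that for almost every $r<R$,
\begin{equation}\label{eqn:stokes}
M(r)=\sum_{\Gamma\cap\partial D_r}\operatorname{sgn}(\cos\phi)\,G_\delta ,
\end{equation}
and that each term satisfies
\begin{equation}\label{eqn:primitive}
|\re G_\delta|\le r|Z_\delta|\big(|\cos\phi|+K(r/R)^a\big).
\end{equation}
Then $e^{K(r/R)^a/a}M(r)/r$ is nondecreasing, and
\begin{equation}\label{eqn:radial}
\int_{D_R}\frac{\sin^2\phi}{|w-w_0|}\,d\mu\le C(K,a)\,\frac{M(R)}R .
\end{equation}
\end{lem}

\begin{proof}
Let $E(r)=\int_{D_r\setminus\{w_0\}}\sin^2\phi\,d\mu$. By the coarea formula, as
measures on $(0,R)$,
\[
\sum|Z_\delta||\cos\phi|\,dr=dM-dE,\qquad\sum|Z_\delta|\,dr\le dM .
\]
Therefore $r^{-1}M\,dr\le dM-dE+K(r/R)^a\,dM$. Dropping $dE$ gives the
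monotonicity, and hence $M(r)\le Cr\,M(R)/R$. Dividing the same inequality by
$r$ gives
\[
r^{-1}dE\le d(M/r)+K(r/R)^ar^{-1}dM,
\]
which integrates to \eqref{eqn:radial}.
\end{proof}

To pass from bounds to finiteness we use a theorem of Bj\"ork, Borcea and
B{\o}gvad.

\begin{thm}[\cite{BBB}]\label{thm:BBB}
Let $\psi$ be subharmonic on a disc, with $\spt\Delta\psi$ of Lebesgue measure
zero. Suppose that on each component of the complement of $\spt\Delta\psi$, the
derivative $\partial\psi/\partial w$ agrees with one of finitely many
holomorphic functions on the disc. Then each point has a neighbourhood on which
there are finitely many harmonic functions $H_j$, such that $\psi$ agrees with
one of them on each component of that complement.
\end{thm}

If $\psi$ is continuous and the $H_j$ are distinct, then $\spt\Delta\psi$ lies in
$\bigcup_{j\ne l}\{H_j=H_l\}$. Near the given point this is a finite union of
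analytic arcs.

\begin{proof}[Proof of the last sentence of Theorem \ref{thm:hol}]
Work in a small disc in $B$. On $\Gamma$, the quantity $|Z_\delta|$ is comparable
to $|\delta|_w$. Hence $|Z_\delta|\ge C^{-1}$ and
$|Z_\delta'|\le C\norm{\delta}\le C|Z_\delta|$. This gives \eqref{eqn:primitive}
with $a=1$, at every centre. Equation \eqref{eqn:stokes} is Stokes' formula for
the closed current $T$.

Lemma \ref{lem:mono} now gives $C^{-1}r\le M(r)\le Cr$ at every point of
$\spt\mu$. So the support has locally finite length, and the labels $\delta$
range over a finite set. After shrinking the disc, the directions $\pm\tau$ stay
a definite distance from some fixed interval of directions $I$.

Since $T$ is a closed integral current in the plane, there is a
$\Lambda$-valued $BV$ function $u$ with $T(\alpha)=\int u\,d\alpha$. It is locally
constant off $\spt\mu$. We claim that it is locally bounded. For
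$w_0\notin\spt\mu$, consider the segments of a fixed length from $w_0$ with
directions in $I$. They sweep out a sector $\Sigma$, on which
$|\sin\phi|\ge C^{-1}$. The average variation of $u$ along these segments is at
most
\[
C\int_{\Gamma\cap\Sigma}\frac{d\HH^1}{|w-w_0|},
\]
which is bounded by \eqref{eqn:radial}. Thus
$\norm{u(w_0)}\le C+C\norm{u}_{L^1}$, as claimed.

For real test functions $\chi$ we have
\begin{equation}\label{eqn:potential}
\int d\chi\wedge Z_u\,dw=\langle T,\chi Z\,dw\rangle=\int\chi\,d\mu .
\end{equation}
The imaginary part says that $\im(Z_u\,dw)=d\psi$ for a Lipschitz function
$\psi$. The real part says that $\Delta\psi=\mu$. Since $u$ takes finitely many
values, Theorem \ref{thm:BBB} applies. So $\spt\mu$ lies locally in a finite union
of arcs, and by the constancy theorem the label is constant on each open arc.
\end{proof}

\subsection{Webs near a nodal fibre}\label{sect:node}

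Now let $f$ be a Lefschetz K3 fibration. Pass to a subsequence such that
$f_*(e^{-\ii\theta_i}\Omega|_{L_i})$ converges on all of $Y$, and call the limit
$\mu$. A priori it may have atoms at the critical values.

Let $D$ be a small disc about a critical value $w=0$, with vanishing cycle
$\nu$. The monodromy is the reflection in $\nu$. The set $f^{-1}D$ retracts onto
the nodal fibre, so $H^3(f^{-1}D,\R)=0$, and $H^2(f^{-1}D,\R)$ is the annihilator
of $\nu$.

After the base change $w=s^2$, the family has a simultaneous resolution
\cite{Atiyah}. The lattice $\Lambda$ becomes constant, and each $Z_\delta$ is
holomorphic in $s$. The local model of the node shows that $Z_\nu$ is odd in $s$,
with a simple zero. We choose the coordinate $w$ so that
$\int_0^wZ_\nu\,dw=w^{3/2}$.

A special Lagrangian cycle in a K3 surface is a holomorphic curve after
hyperk\"ahler rotation \cite{King}. Each label is therefore a sum of the classes
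$\delta_a$ of irreducible curves, which we call its \emph{constituents}. They
satisfy
\[
\delta_a^2\ge-2,\qquad\omega_X(\delta_a)=0,\qquad Z_{\delta_a}\tau>0 .
\]
Call a constituent \emph{light} if it is $\pm\nu$, and \emph{heavy} otherwise.

\begin{lem}\label{lem:heavy}
If $D$ is small, every heavy constituent satisfies
$\norm{\delta_a}\le C|Z_{\delta_a}|$ throughout $D$.
\end{lem}

\begin{proof}
The classes $\re\Omega_w$, $\im\Omega_w$ and $\omega_X$ span a positive definite
$3$-plane, which varies continuously with $s$, including at $s=0$. Its
orthogonal complement is negative definite. So
$\norm{\delta_a}^2\le C|Z_{\delta_a}|^2+C$, which proves the claim for all but
finitely many classes.

For the remaining classes it suffices to show that $Z_{\delta_a}(0)\ne0$.
Otherwise $\delta_a$ is orthogonal to the $3$-plane at $s=0$. It is then a
$(-2)$-class of type $(1,1)$ on the resolved fibre, so $\pm\delta_a$ is effective
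by Riemann--Roch. The pullback of $\omega_X$ has positive degree on every
irreducible curve except the exceptional one. Hence $\delta_a=\pm\nu$.
\end{proof}

\begin{lem}\label{lem:node}
The total label of $T$ crossing a small circle about $0$ is a multiple of $\nu$.
Moreover $\mu(D_r(0))\le Cr$, and only finitely many heavy constituents occur
near $0$, with bounded multiplicities. The integral in \eqref{eqn:radial} is
finite for the centre $0$. It is uniformly bounded for the discs
$D_{|w_0|/2}(w_0)$ with $w_0$ near $0$.
\end{lem}

\begin{proof}
Let $\chi$ be a test function on $D$ which is constant near $0$. For a closed
$2$-form $\beta$ on $f^{-1}D$, the form $d\chi\wedge\beta$ is adapted and exact.
Hence $\langle T,[d\chi\wedge\beta]\rangle=0$. The total label is thus
annihilated by $H^2(f^{-1}D,\R)$, which proves the first claim.

Next write $e^{-\ii\theta}\Omega=d\eta$ on $f^{-1}D$. The form $\eta$ is closed on
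fibres, and $\int_\delta\eta$ is a primitive of $Z_\delta\,dw$. Its value at $s=0$
is a linear function of $\delta$ which vanishes on $\nu$. After subtracting a
closed form from $\eta$, we may assume that this value is zero. Stokes' formula
on $L_i$ gives
\[
\int\chi\,d\mu=-\lim\int_{L_i}d\chi\wedge\eta=-\langle T,[d\chi\wedge\eta]\rangle .
\]
This proves \eqref{eqn:stokes} for the centre $0$, with any atom included in
$M(r)$.

For a light constituent, $G_{\delta_a}=\frac23wZ_{\delta_a}$. For a heavy one,
Lemma \ref{lem:heavy} gives $G_{\delta_a}=wZ_{\delta_a}(1+O(|w|^{1/2}))$. The
periods of the constituents of a label all have the same argument. Summing over
them gives \eqref{eqn:primitive} with $a=1/2$. Lemma \ref{lem:mono} then gives
$\mu(D_r(0))\le Cr$ and \eqref{eqn:radial}.

On $D_{|w_0|/2}(w_0)$, both kinds of constituent satisfy
$|Z_{\delta_a}'|\le C|Z_{\delta_a}|/|w_0|$. So Lemma \ref{lem:mono} applies with
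$R=|w_0|/2$, $a=1$ and a uniform $K$. We also have $M(R)\le CR$. This gives the
uniform bound in \eqref{eqn:radial}, and a uniform bound on the density
$|Z_\delta|$. Lemma \ref{lem:heavy} then bounds the heavy constituents and their
number.
\end{proof}

In particular $\mu$ has no atom at $0$. The multiplicity of $\nu$ is not yet
controlled, because $|Z_\nu|\sim|w|^{1/2}$. Bounding it is the main step.

\begin{prop}\label{prop:node}
Near $0$, the support of $\mu$ is a finite graph.
\end{prop}

\begin{proof}
Pull $T$ back to the punctured $s$-disc, where it is a locally finite graph by
Theorem \ref{thm:hol}. The total label crossing a circle is the sum of a multiple
of $\nu$ and its reflection, which is zero. So $T$ again has a single-valued
$\Lambda$-valued potential $u$, and $u$ is locally bounded on the punctured disc.
We show that it is bounded near $0$.

Let $\Gamma^h$ be the part of $\Gamma$ where the label has a heavy constituent.
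There $\HH^1\le C\mu$. By Lemma \ref{lem:node}, the direction of $\Gamma^h$ in the
$w$-plane is within $O(|w|^{1/2})$ of a fixed finite set $\mathcal D$.

Put $\zeta=s^3=w^{3/2}$, so that $d\zeta=Z_\nu\,dw$. The light constituents of a
label contribute a nonnegative multiple of $\nu$, oriented in the direction of
increasing $\re\zeta$. Hence, along a path on which $\im\zeta$ increases, their
contributions to the jumps of $u$ are multiples of $\nu$ of one fixed sign.

Take a point $P$ off the graph and close to $0$. Consider the rays from $P$ which
are straight in the coordinate $\zeta$, with directions $\alpha\in(0,\pi)$. We
can find an interval $I$ of such directions, with $|I|\ge C^{-1}$, for which:
\begin{enumerate}
\item the rays stay in $\{|\zeta|\ge C^{-1}|\zeta(P)|\}$;
\item their initial directions in the $w$-plane are a definite distance from
$\pm\mathcal D$;
\item so are their asymptotic directions in the $w$-plane.
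\end{enumerate}
Indeed, each condition excludes a bounded number of short intervals of $\alpha$.
Follow these rays to a fixed small circle about $0$, and let $\Sigma$ be the
region that they sweep out. Their average number of crossings with $\Gamma^h$ is
at most
\begin{equation}\label{eqn:crossings}
C\int_{\Gamma^h\cap\Sigma}\frac{|d\zeta|}{|\zeta-\zeta(P)|}.
\end{equation}

Fix a small $\kappa>0$, and split $\Sigma$ into three parts.
\begin{itemize}
\item Near $P$, where $|w-w(P)|\le\kappa|w(P)|$, the integrand is comparable to
$|dw|/|w-w(P)|$. Condition 2 gives $|\sin\phi|\ge C^{-1}$ for the centre $w(P)$.
\item Where $|w|\ge|w(P)|/\kappa$, the integrand is comparable to $|dw|/|w|$.
Condition 3 gives $|\sin\phi|\ge C^{-1}$ for the centre $0$.
\item On the rest, condition 1 shows that the integrand is at most
$C|dw|/|w(P)|$. The length of $\Gamma^h$ there is at most $C|w(P)|$.
\end{itemize}
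Lemma \ref{lem:node} bounds the first two contributions, and the third is
bounded. So \eqref{eqn:crossings} is bounded independently of $P$.

Some ray therefore avoids the vertices, is transverse to the edges, and meets
$\Gamma^h$ a bounded number of times. The heavy part of each jump of $u$ is
bounded, and so is $u$ on the outer circle. Thus $u(P)=O(1)+m\nu$, with $m$ of a
fixed sign. The same argument with $\alpha\in(-\pi,0)$ gives $u(P)=O(1)+m'\nu$,
with $m'$ of the opposite sign. Hence $u(P)$ is bounded.

The form $Z_u\,dw=2sZ_u\,ds$ now has bounded coefficients, so
\eqref{eqn:potential} extends across the puncture. As before, we obtain a
Lipschitz subharmonic function $\psi$ on the full $s$-disc, whose Laplacian is
the pullback of $\mu$. Off the graph, $\partial\psi/\partial s$ is one of finitely
many holomorphic functions. Theorem \ref{thm:BBB}, applied at $s=0$, completes the
proof.
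\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:web}]
By Theorem \ref{thm:hol}, Lemma \ref{lem:node}, Proposition \ref{prop:node} and
the compactness of $Y$, the limit $T$ is a finite web and item 1 holds. The edge
conditions pass from almost every point to every point by the continuity of
$|\delta|_x$.

For item 2, every point of $\spt\mu$ is a limit of points of $f(\spt L_i)$.
Conversely, let $y$ be a subsequential limit of such points. Take a small disc
$D$ about $y$, and a closed round annulus $A\subset D\cap B$ centred at $y$.

Suppose that $f(\spt L_i)$ misses a circle of $A$ about $y$, for some large $i$
in the subsequence. The part of $L_i$ over the inside of that circle is then a
nonzero special Lagrangian cycle in $f^{-1}D$. This is impossible, since $\Omega$
is exact there. So $f(\spt L_i)$ meets all of these circles, and we find
$C^{-1}/\epsilon$ disjoint balls of radius $\epsilon$ over $A$, centred on
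$\spt L_i$.

Over $A$, the rescaled metrics are uniformly bi-Lipschitz to product metrics of
bounded geometry. The usual density bound for mass minimisers gives mass at
least $C^{-1}\epsilon^3$ in each ball. Hence $\mu(A)>0$. As $D$ is arbitrarily
small, $y\in\spt\mu$.

For item 3, take a class in $H^3(X,\R)$. Since $H^3(f^{-1}D,\R)=0$, it has a
representative which vanishes near the singular fibres. Since $H^3(K3,\R)=0$, we
can subtract the differential of a fibrewise primitive, so that the
representative $\alpha$ also restricts to zero on every fibre. Such a closed form
is adapted, so $\int_{L_i}\alpha\to\langle T,[\alpha]\rangle$. The classes $[L_i]$
therefore converge in $H_3(X,\R)$, to a class determined by $T$. They lie in a
lattice, so they are eventually constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wall}]
A smooth conic $Q$ in the space of quartic surfaces defines a hypersurface $X_Q$
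of bidegree $(2,4)$. Take a general plane section $\Delta$ of the discriminant,
and a general point $p\in\Delta$. The conics in this plane having contact of
order at least three with $\Delta$ at $p$ have no other base point. By Bertini's
theorem, a general one $Q_0$ has contact exactly three at $p$. Elsewhere it meets
$\Delta$ transversally, at quartics with a single node. Thus $X_{Q_0}$ has one
singular point, $z_1^2+z_2^2+z_3^2=w^3$.

Let $Q$ be a nearby conic which meets $\Delta$ at the points $w=-\rho,0,\rho$,
with $\rho$ small. Then $X=X_Q$ is a Lefschetz K3 fibration. We take $\omega_X$
from the ambient space.

Fix small disjoint discs about the critical values of $X_{Q_0}$. Outside the
concentric discs of half the radius, the lower bound $M(r)\ge C^{-1}r$ is uniform
in $Q$. So there is $V_0>0$, independent of small $\rho$, such that every limit
web of mass less than $V_0$ is contained in the interiors of these discs.

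In one such disc, all fibres are close to a fixed nodal quartic. Let
$Z^0_\delta$ be its period, which vanishes on $\nu$ and is monodromy invariant.
The proof of Lemma \ref{lem:heavy} applies uniformly in $Q$. If the disc is
small, it shows that $\re(Z^0_{\delta_a}\tau)>0$ for every heavy constituent. But
the vertex conditions give $\langle T,Z^0dw\rangle=0$ on the disc. So all
constituents are light, and the web consists of closed trajectories and saddle
connections of the holomorphic quadratic differential $Z_\nu^2\,dw^2$.

In a disc, such a differential has no closed geodesics or geodesic loops, and
two points are joined by at most one geodesic \cite[\S14]{Strebel}. So the web
lies in the disc about $p$. There, after rescaling, the differential tends to a
constant multiple of $w(w^2-1)\,dw^2$ as $\rho\to0$. For this limit, the segments
$[-1,0]$ and $[0,1]$ are saddle connections with perpendicular periods. They meet
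at an angle $3\pi/2$ on both sides, so their union is a geodesic.

For small $\rho$ there are therefore exactly two saddle connections, with
$\R$-independent periods $Z_1,Z_2$. Let $\gamma_1,\gamma_2$ be the vanishing
cycles lying over them. Every nonempty limit web of mass less than $V_0$ has phase
$\arg Z_1$ or $\arg Z_2$ modulo $\pi$. For small $\rho$, the class
$\gamma_1+\gamma_2$ has period $|Z_1+Z_2|<V_0$, and its phase is neither of these.
Theorem \ref{thm:web} now gives the result.
\end{proof}

\subsection{Open questions}

\begin{Question}
Which finite webs, and which tropical cycles, are limits of special Lagrangian
cycles?
\end{Question}

Theorem \ref{thm:trop} produces only asymptotically calibrated cycles. For webs,
an exact solution requires vertex models. These are known for ALE and ALF fibres
\cite{EL}, and are conjectured in \cite{DS} for K3 surfaces.

\begin{Question}
Does Theorem \ref{thm:web} extend to associatives in Kovalev--Lefschetz
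fibrations of $G_2$-manifolds, or to singular fibres with infinite monodromy?
\end{Question}

Proposition \ref{prop:lsc} applies in both settings away from the singular
fibres. In the first, the base has dimension three, so a web has no scalar
potential $\psi$, and mass may run along the discriminant link. In the second,
infinitely many classes can have small period, and Lemma \ref{lem:heavy} is no
longer available.

\end{document}
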